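\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{Remark}{Remark}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\cX{{\cal X}^1(M)}
\def\e{\varepsilon}
\def\inte{\operatorname{int}}

\begin{document}

\title{Periodic orbits in chain recurrent classes\\ with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for an open and dense set of $C^1$ vector fields in any dimension, a chain recurrent class with singularities of different indices contains periodic orbits. Generically, so does the class of a singularity whose unstable manifold is joined to its stable manifold by pseudo-orbits that stay away from the singularity. These are two cases of a conjecture of Bonatti. We assume neither domination nor the absence of homoclinic tangencies.
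\end{abstract}

\section{Introduction}

A description of typical dynamics begins with its elementary pieces, the chain recurrent classes. For a $C^1$ generic system, a class that contains a periodic orbit is the homoclinic class of that orbit \cite{BC04}. Generic diffeomorphisms, and hence their suspensions, can also have classes without periodic orbits \cite{BD02}. Singularities are expected to prevent this. In their discussion of the Palis conjectures for flows, Bonatti, Gan and Yang \cite{BGY11} record the following conjecture from \cite{Bon11}, whose conclusion is a hypothesis of their main theorem.

\begin{Conjecture}[Bonatti]
For a $C^1$ generic vector field, every non-trivial chain recurrent class that contains a singularity also contains a periodic orbit.
\end{Conjecture}

The connecting lemma gives a homoclinic loop of the singularity, and unfolding the loop gives a periodic orbit. In general only one of the two connections between this orbit and the singularity is transverse. The problem is to make the other one robust. In the cases known so far, this is done with a dominated splitting, which is either assumed or deduced from the absence of homoclinic tangencies. We give two mechanisms that do not need one.

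Let us fix the terminology. Let $M$ be a closed Riemannian manifold of dimension $d$, let $\cX$ be the space of $C^1$ vector fields on $M$, and let $\phi_t$ be the flow of $X\in\cX$. A \emph{critical element} is a singularity or a periodic orbit. The \emph{index} of a hyperbolic singularity $\sigma$ is $\dim W^s(\sigma)$, and that of a hyperbolic periodic orbit $\gamma$ is $\dim W^s(\gamma)-1$. The \emph{saddle value} $I(\sigma)$ is the sum of the largest negative and the smallest positive real part of the eigenvalues of $DX(\sigma)$.

We write $x\dashv y$ if for every $\e>0$ there are points $x=x_0,\dots,x_n=y$, with $n\ge1$, and times $t_i\ge1$ such that $d(\phi_{t_i}(x_i),x_{i+1})<\e$. For a compact set $Q$, we write $x\dashv_Q y$ if moreover the arcs $\phi_{[0,t_i]}(x_i)$ can be taken in the $\e$-neighborhood of $Q$. The \emph{chain recurrent class} $C(\alpha)$ of a critical element $\alpha$ is the set of points $x$ with $\alpha\dashv x\dashv\alpha$. It is \emph{non-trivial} if $C(\alpha)\ne\alpha$.

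\begin{theoremalph}\label{A}
There is an open and dense set ${\cal O}\subset\cX$ with the following property. If $X\in\cal O$ and a chain recurrent class of $X$ contains singularities of indices $s_1<s_2$, then it contains hyperbolic periodic orbits of indices $s_1$ and $s_2-1$.
\end{theoremalph}

The second result also applies to a class with a single singularity. We say that $\sigma$ has a \emph{direct return} if there are a compact set $Q$ with $\sigma\notin Q$ and points $q\in W^u(\sigma)$, $p\in W^s(\sigma)$ such that $q\dashv_Q p$. Nothing is assumed about the dynamics in $Q$.

\begin{theoremalph}\label{B}
There is a dense $G_\delta$ set of $X\in\cX$ with the following property. If a singularity $\sigma$ of index $s$ has a direct return, then $C(\sigma)$ contains a hyperbolic periodic orbit. Its index can be taken to be $s-1$ if $I(\sigma)>0$, and $s$ if $I(\sigma)<0$.
\end{theoremalph}

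Gan, Yang and Zheng \cite[Question 1]{GYZ} asked how the indices of the periodic orbits in a class are related to the index of its singularity, and answered this for Lyapunov stable classes away from tangencies. The proof of Theorem~\ref{A} gives a relation that holds for all classes.

\begin{theoremalph}\label{C}
There is a dense $G_\delta$ set of $X\in\cX$ such that, for every singularity $\sigma$ of index $s$:
\begin{itemize}
\item if $C(\sigma)$ contains a periodic orbit of index at most $s-1$, it contains one of index $s-1$;
\item if $C(\sigma)$ contains a periodic orbit of index at least $s$, it contains one of index $s$.
\end{itemize}
\end{theoremalph}

A \emph{heterodimensional cycle} consists of two hyperbolic periodic orbits of different indices, each having an unstable manifold that meets the stable manifold of the other.

\begin{Corollary}
Let $C$ be a chain recurrent class of a $C^1$ generic vector field $X$.
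\begin{enumerate}
\item If $C$ contains singularities of different indices, or a singularity with a direct return, then $C$ is a homoclinic class. In particular it is transitive.
\item If $C$ contains singularities whose indices differ by at least two, then $X$ is a $C^1$ limit of vector fields with a heterodimensional cycle.
\end{enumerate}
\end{Corollary}

The second item gives, for such vector fields, one of the alternatives in the Palis-type conjecture \cite[Conjecture 4]{BGY11}.

\begin{Remark}
We do not prove Bonatti's conjecture in full. Our results leave out the classes whose singularities all have the same index and have no direct return. A generic Lorenz attractor is of this kind, although it has periodic orbits for other reasons: its separatrices are dense in it, so they come arbitrarily close to the singularity before any return.
\end{Remark}

The conjecture was known in the following cases.
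\begin{itemize}
\item In dimension three, away from homoclinic tangencies or for classes with a dominated splitting, by Gan and Yang \cite{GY18}.
\item In any dimension, for Lyapunov stable classes away from homoclinic tangencies, by Gan, Yang and Zheng \cite{GYZ}.
\item For singular hyperbolic classes and for star flows, by Li, Pacifico, Yang, Yang and Zheng \cite{LPYYZ}, following \cite{PYY23}.
\end{itemize}
Here is some related work.
\begin{itemize}
\item Robust classes with singularities of different indices exist, both among attractors \cite{BLY13} and among star flows \cite{BdL21}. For star flows the indices in a class differ by at most one \cite{SGW14}. The Corollary extends this bound to generic vector fields away from heterodimensional cycles.
\item For diffeomorphisms away from tangencies, a proof that generic classes contain periodic orbits has been announced in \cite{YY26}. We do not use it.
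\end{itemize}

Both proofs produce a periodic orbit $R$ whose unstable manifold cuts $W^s(\sigma)$ transversely and whose stable manifold is $C^1$ close to a prescribed piece of $W^s(\sigma)$. It then remains to show that $R$ can be reached from the class. In Theorem~\ref{A} this comes from a transverse connection between the singularities. The work lies in constructing $R$ for arbitrary eigenvalues, which we do by renormalizing the two passages near the singularities against each other. In Theorem~\ref{B} we perturb near $\sigma$ so that $W^s(\sigma)$ takes the place of $W^s(R)$. A direct return does not see this perturbation.

Several ingredients are borrowed. The cross form of return maps is Shilnikov's \cite{SSTC}, and three-dimensional cycles between singularities of different indices were studied by Bykov \cite{Byk93}. Intersections between the invariant manifolds of a singularity and of nearby periodic orbits go back to Liao \cite{Lia89} and are used in \cite{GY18,GYZ}. The scheme of creating a cycle inside a generic class and then unfolding it is that of \cite{ABCDW}.

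\section{Preliminaries}

\subsection{Chain recurrence}

By subdividing arcs, one can always take $t_i\in[1,2]$ in the definitions above. This gives the following standard facts.
\begin{itemize}
\item The relations $x\dashv y$ and $x\dashv_Q y$ are closed in $(X,x,y)$.
\item The relation $\dashv_Q$ depends only on the restriction of $X$ to an arbitrarily small neighborhood of $Q$.
\item One has $x\dashv_Qy$ for $X$ if and only if $y\dashv_Qx$ for $-X$.
\end{itemize}
If $\beta$ is a hyperbolic critical element with a non-trivial class, then $C(\beta)$ meets $W^s(\beta)\setminus\beta$; see \cite[Section 2]{BGY11}. The continuation of $\beta$ for a nearby field $Y$ is written $\beta_Y$, or just $\beta$. Compact parts of its invariant manifolds vary continuously with $Y$ in the $C^1$ topology. A \emph{connection from $\alpha$ to $\beta$} is an orbit in $W^u(\alpha)\cap W^s(\beta)$ other than $\alpha$ and $\beta$.

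\subsection{Local perturbations}

\begin{Lemma}\label{realize}
Let $Y$ be $C^\infty$, let $\Sigma$ be a smooth transverse disc such that $\phi_{[0,\tau]}(\Sigma)$ is an embedded flow box, and let $K\subset\inte\Sigma$ be compact. Let $h$ be a $C^\infty$ diffeomorphism of $\Sigma$, supported in $K$ and $C^1$ close to the identity. Then there is a $C^\infty$ field $Z$, equal to $Y$ outside the flow box, whose passage map through the box is $\phi_\tau\circ h$. Moreover $Z\to Y$ in $\cX$ as $h\to{\rm id}$ in the $C^1$ topology.
\end{Lemma}

\begin{proof}
Use flow box coordinates, in which $Y=\partial_t$. Let $\chi$ be a smooth function equal to $0$ near $t=0$ and to $1$ near $t=\tau$. Put $h_t={\rm id}+\chi(t)(h-{\rm id})$ and $Z=\partial_t+\chi'(t)(h-{\rm id})\circ h_t^{-1}$.
\end{proof}

Consider the Poincar\'e map of a smooth field along a compact arc of orbit. By the lemma, small perturbations supported near any chosen subarc can change its $1$-jet slightly, make it affine near the base point, or compose it with small translations on a fixed neighborhood of that point.

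A field is \emph{linear near} a singularity if it is linear in some smooth chart. It is linear near a periodic orbit if the first return map to a cross-section is linear in some smooth chart.

\begin{Lemma}\label{normal}
Let $\Gamma$ be a connection from $\alpha$ to $\beta$, where $\alpha,\beta$ are hyperbolic critical elements of $X$, possibly equal. Then $X$ is a limit of $C^\infty$ fields that are linear near $\alpha$ and $\beta$ and have connections from $\alpha$ to $\beta$ converging to $\Gamma$.
\end{Lemma}

\begin{proof}
Approximate $X$ by a smooth field and cut off the nonlinear terms in very small neighborhoods of $\alpha$ and $\beta$. For a periodic orbit this uses Lemma~\ref{realize}. We obtain fields $Y\to X$.

To restore the connection, fix a small ball that $\Gamma$ crosses once, a non-negative bump function $\chi$ supported in it and positive on part of $\Gamma$, and a section $\Sigma$ just after it. Consider the fields $Y+\chi v$, where $v\in\RR^d$ is constant in a chart. Choose a point of $W^u(\alpha_Y)$ just before the ball and a point of $W^s(\beta_Y)\cap\Sigma$, both converging to points of $\Gamma$. The orbit of the first point hits $\Sigma$ at a point that is a $C^1$ function of $v$. For $Y=X$ this function is a submersion at $v=0$, provided the ball is small. Hence for $Y$ close to $X$ some small $v$ joins the two points.
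\end{proof}

\subsection{Generic results}

\begin{Lemma}\label{generic}
There is a dense $G_\delta$ set ${\cal G}\subset\cX$ such that every $X\in\cal G$ has the following properties.
\begin{enumerate}
\item All critical elements are hyperbolic.
\item A class that contains a periodic orbit is the homoclinic class of that orbit.
\item For every critical element $\alpha$, one has $C(\alpha)\subset\overline{W^u(\alpha)}$.
\item Let $\alpha,\beta$ be critical elements, possibly equal, and let $z\in C(\alpha)\cap W^s(\beta)\setminus\beta$. Then there are fields $Y$ arbitrarily close to $X$, equal to $X$ near $\alpha$, near $\beta$ and near the forward orbit of $z$, for which $z\in W^u(\alpha)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Item 1 is the Kupka--Smale theorem. Items 2 and 3 are standard consequences of the connecting lemma for pseudo-orbits \cite{BC04} together with \cite{CMP03}; see also \cite{GY18,GYZ} for flows.

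For item 4 we use the $C^1$ connecting lemma \cite{Hay97,WX00} in the following form. Given a regular non-periodic point $z'$ and a neighborhood $\cal U$ of $X$, there are $T,\rho>1$ such that the following holds for all small $\delta$. Suppose that $a$ and $b$ lie outside the $\delta$-neighborhood of $\phi_{[-T,0]}(z')$, and that the forward orbit of $a$ and the backward orbit of $b$ meet the ball $B(z',\delta/\rho)$. Then some $Y\in\cal U$, equal to $X$ outside that neighborhood, has $b$ on the forward orbit of $a$.

Take $z'=\phi_{-1}(z)$ and $b=z$. For small $\delta$, the perturbation avoids neighborhoods of $\alpha$, of $\beta$ and of the forward orbit of $z$. By item 3 we can take $a$ in a small local unstable manifold of $\alpha$.
\end{proof}

\subsection{Simple singularities}\label{boxes}

Let $\sigma$ be a hyperbolic saddle, and let $-\nu<0<\lambda$ be the real parts of its eigenvalues that are closest to zero, so that $I(\sigma)=\lambda-\nu$. We call $\sigma$ \emph{simple} if $I(\sigma)\ne0$ and each of these two real parts is attained by just one simple real eigenvalue or one simple complex pair. For an open and dense set of fields, all singularities are hyperbolic and all saddles are simple.

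The stable space of a simple saddle is the sum of a \emph{leading} space, of dimension one or two, and a strong stable space $E^{ss}$. The latter is tangent to the strong stable manifold $W^{ss}(\sigma)$.

A \emph{box} for $\sigma$ is a set $B=\{|y|\le r,\ |x|\le r\}$, in a smooth chart adapted to the stable and unstable spaces, together with a neighborhood $\cal U$ of $X$. We take both so small that the following holds for $Y\in\cal U$.
\begin{itemize}
\item $\sigma_Y\in\inte B$ is simple, and its saddle value has constant sign.
\item $Y$ is transverse to the entrance face $\Sigma=\{|y|=r,\ |x|<r\}$.
\item The local stable, strong stable and unstable manifolds of $\sigma_Y$ in $B$ are discs that vary continuously with $Y$ in the $C^1$ topology.
\end{itemize}
Their boundaries are spheres $\SS^{ss}_Y\subset\SS^s_Y\subset\Sigma$ and $\SS^u_Y\subset\partial B$. The first may be empty.

\subsection{Return maps in cross form}

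\begin{Lemma}\label{cross}
Let $\Delta\subset\RR^m$ and $\Omega\subset\RR^{d-1-m}$ be closed balls, and let $(c,\zeta)\in\Delta\times\Omega$ be coordinates on part of a cross-section. Let $(f,g)\colon\Delta\times\Omega\to\inte(\Delta\times\Omega)$ be a $C^1$ map whose four partial derivatives have norm at most $1/4$. Suppose that, for every $(c,\zeta)$, the orbit of $(c,g(c,\zeta))$ reaches $(f(c,\zeta),\zeta)$ after a time which is at least $1$ and depends continuously on $(c,\zeta)$.

Then there is a hyperbolic periodic orbit of index $m$. Its stable manifold contains a $C^1$ graph over $\Delta$ and its unstable manifold contains a $C^1$ graph over $\Omega$, both of slope at most $1$.
\end{Lemma}

\begin{proof}
The map $(f,g)$ is a $1/2$-contraction for the maximum norm. Its fixed point $(c^*,\zeta^*)$ lies on a periodic orbit. Let $P$ be the corresponding return map. Differentiating the identity $P(c,g(c,\zeta))=(f(c,\zeta),\zeta)$ describes a subspace of dimension $d-1$ of the graph of $DP$, hence the whole graph. So whenever $DP(\dot c,\dot\zeta)=(\dot c',\dot\zeta')$, also for complex vectors,
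$$\max(|\dot c'|,|\dot\zeta|)\le\tfrac12\max(|\dot c|,|\dot\zeta'|).$$
This excludes eigenvalues of modulus one.

Given $c_0\in\Delta$, the equations
$$c_{n+1}=f(c_n,\zeta_{n+1}),\qquad \zeta_n=g(c_n,\zeta_{n+1})\qquad(n\ge0)$$
define a $1/2$-contraction on sequences with the supremum norm. Their solution is a $C^1$ function of $c_0$ with derivative of norm at most $1$, and it describes a forward orbit. The numbers $a_n=\max(|c_n-c^*|,|\zeta_{n+1}-\zeta^*|)$ are bounded and satisfy $a_n\le\frac12\max(a_{n-1},a_{n+1})$, so they tend to zero. Thus the graph of $c_0\mapsto\zeta_0$ lies in the stable manifold. Backward sequences give the unstable graph, and the dimensions of the two graphs determine the index.
\end{proof}

\section{Periodic orbits along the stable manifold of a singularity}

\subsection{The passage near the singularity}

Let $Y$ be smooth and linear near a saddle $\sigma$ of index $s$, and put $u=d-s$. In a chart $E^s\times E^u$ we have $Y(y,x)=(A^sy,A^ux)$ on $\{|y|\le1,\ |x|\le1\}$. We choose the norms so that $e^{tA^s}$ and $e^{-tA^u}$ are contractions for $t>0$.

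Let $\Delta$ be a closed ball centered at $0\in\RR^{s-1}$. Let $\iota\colon\Delta\to E^s\cap\{|y|<1\}$ be a smooth embedding transverse to the flow, and put $p=\iota(0)$. The points $(\iota(c),x)$ with $x$ small form a cross-section $\Sigma^{in}$ with coordinates $(c,x)$. It meets the local stable manifold in $\{x=0\}$. Fix also $q\in E^u$ with $0<|q|<1$.

\begin{Lemma}\label{criterion}
Let $Y_j$ be fields equal to $Y$ on the linear neighborhood. Let $S_j\to\infty$ and $\e_j\to0^+$ satisfy
\begin{equation}\label{small}
\e_j^{-1}\|e^{-S_jA^u}\|\to0 .
\end{equation}
Let $\Omega\subset E^u$ be a closed ball centered at $0$, and let $b_j,t_j,c_j$ be $C^1$ functions of $(c,\zeta)\in\Delta\times\Omega$, with values in $E^u$, $\RR$ and $\Delta$. Assume that:
\begin{itemize}
\item $b_j\to0$ and $c_j\to0$ in the $C^1$ topology, and $t_j$ is $C^1$ bounded;
\item the $Y_j$-orbit of $\big(e^{(S_j+t_j)A^s}\iota(c),\,q+b_j\big)$ reaches $(\iota(c_j),\e_j\zeta)$, after a positive time that depends continuously on $(c,\zeta)$.
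\end{itemize}
Then, for large $j$, the field $Y_j$ has a hyperbolic periodic orbit $R_j$ of index $s-1$ such that $W^u(R_j)$ has a transverse intersection with $W^s(\sigma)$. Moreover $W^s(R_j)\cap\Sigma^{in}$ contains the graph of a map $\Delta\to E^u$, and these maps tend to $0$ in the $C^1$ topology.
\end{Lemma}

\begin{proof}
Use the coordinates $(c,\zeta)$ on $\Sigma^{in}$, where $x=\e_j\zeta$. Put
$$g_j=\e_j^{-1}e^{-(S_j+t_j)A^u}(q+b_j).$$
The linear flow takes the point with coordinates $(c,g_j)$ to $\big(e^{(S_j+t_j)A^s}\iota(c),q+b_j\big)$ in time $S_j+t_j$. The orbit then reaches the point with coordinates $(c_j,\zeta)$. By \eqref{small}, $(c_j,g_j)\to0$ in the $C^1$ topology, so Lemma~\ref{cross} applies. The unstable graph crosses $\{\zeta=0\}\subset W^s(\sigma)$ transversely. In the coordinates $(c,x)$, the stable graph has $C^1$ size $O(\e_j)$.
\end{proof}

\subsection{Linear transitions}\label{transition}

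Let $H\subset E^u$ be a hyperplane not containing $A^uq$. The points $(y,q+b)$, with $(y,b)\in E^s\times H$ small, form a cross-section $\Sigma^{out}$.

Suppose that the orbit $\Gamma'$ of $(0,q)$ is a connection, and that it reaches the origin of another cross-section with coordinates $(a,x)\in H_1\times E_1$. Suppose that
\begin{equation}\label{dims}
\dim H_1=s-1-k,\qquad \dim E_1=u+k,\qquad k\ge0 .
\end{equation}
We use Lemma~\ref{realize} in a thin flow box around a piece of $\Gamma'$ outside the linear neighborhoods. It lets us assume that the Poincar\'e map $G\colon E^s\times H\to H_1\times E_1$ is linear near $0$, and that $G(0\times H)\cap(H_1\times0)=0$.

The quotient
$$N=(H_1\times E_1)\big/\big(G(0\times H)\oplus(H_1\times0)\big)$$
has dimension $k+1$. Let $\pi y$ and $\pi_1x$ be the classes in $N$ of $G(y,0)$ and $(0,x)$. The linear maps $\pi\colon E^s\to N$ and $\pi_1\colon E_1\to N$ are both onto. Rewrite the equation $(a,x)=G(y,b)$ as $(a,0)-G(0,b)=G(y,0)-(0,x)$. This shows that there is a linear map $\Lambda$ such that
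\begin{equation}\label{split}
(a,x)=G(y,b)\quad\Longleftrightarrow\quad \pi_1x=\pi y\ \text{ and }\ (a,b)=\Lambda(x,y).
\end{equation}

Finally, let $y^*\in E^s$ and $x^*\in E_1$ be small. A perturbation in the same flow box replaces $G$, on a fixed neighborhood of $0$, by
\begin{equation}\label{shift}
(y,b)\mapsto G(y-y^*,b)+(0,x^*).
\end{equation}
This perturbation tends to zero with $(y^*,x^*)$. We will take $y^*=e^{SA^s}p$. The exit coordinate $y=e^{(S+t)A^s}\iota(c)$ then satisfies
$$y-y^*=e^{SA^s}v(c,t),\qquad\text{where}\quad v(c,t)=e^{tA^s}\iota(c)-p .$$

\subsection{Heteroclinic cycles}

The next proposition makes no assumption on eigenvalues or saddle values.

\begin{Proposition}\label{hetero}
Let $\sigma$ be a hyperbolic singularity of $Y$ of index $s$, and let $\alpha$ be a hyperbolic critical element of index less than $s$. Suppose that there are a transverse connection $\Gamma$ from $\alpha$ to $\sigma$ and a connection $\Gamma'$ from $\sigma$ to $\alpha$.

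Then $Y$ is a limit of fields having a hyperbolic periodic orbit $R$ of index $s-1$, with transverse connections from $\alpha$ to $R$ and from $R$ to $\sigma$.
\end{Proposition}

\begin{proof}
{\bf Step 1: the model.} By Lemma~\ref{normal} applied to $\Gamma'$, we may assume that $Y$ is smooth and linear near $\sigma$ and $\alpha$. The connection $\Gamma$ persists because it is transverse. We take the two linear neighborhoods small and disjoint.

Let $E_1^s\times E_1^u$ be the linearizing chart at $\alpha$. It is a chart of $M$ if $\alpha$ is a singularity, and a chart of a cross-section if $\alpha$ is periodic. Write $\Phi_T=(\Phi^s_T,\Phi^u_T)$ for the linear flow $e^{TA_1}$ in the first case, and for the $T$-th power of the return map in the second, where $T$ is an integer. With adapted norms, $(y,x)$ and $\Phi_T(y,x)$ are joined by an orbit arc in the linear neighborhood whenever both lie in the unit bidisc.

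Inside the unit balls, choose points $q_1\in E^u_1$ and $p\in E^s$ on $\Gamma$, and points $q\in E^u$ and $p_1\in E^s_1$ on $\Gamma'$. If $\alpha$ is a singularity, let $H_1\subset E_1^s$ be a hyperplane transverse to the flow at $p_1$. If $\alpha$ is periodic, let $H_1=E_1^s$.

In both cases the points $(p_1+a,x)$, with $(a,x)\in H_1\times E_1^u$ small, form a cross-section, and \eqref{dims} holds with $E_1=E_1^u$. Here $k=s-{\rm ind}(\alpha)\ge1$ for a singularity, and $k=s-1-{\rm ind}(\alpha)\ge0$ for a periodic orbit. We make the transition along $\Gamma'$ linear as in Section~\ref{transition}, in a flow box disjoint from $\overline\Gamma$.

\medskip\noindent
{\bf Step 2: balancing the two passages.} Give $N$ an inner product and put
$$U_T=\pi_1(\Phi^u_T)^{-1}\colon E^u_1\to N,\qquad V_S=\pi e^{SA^s}\colon E^s\to N .$$
Both maps are onto, and they tend to zero as $T,S\to\infty$. Let $\Theta_T=(U_TU_T^*)^{-1/2}$, so that $\Theta_TU_T$ has orthonormal rows. Set
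$$\rho(T,S)=\|\Theta_TV_S\|.$$
For fixed $T$, this is continuous in $S$ and tends to $0$ as $S\to\infty$. For fixed $S$, it tends to infinity with $T$, because $\rho(T,S)\ge\|V_S\|/\|U_T\|$.

Put $\e_j=1/j$. First choose $S_j^0\ge j$ such that $\|e^{-SA^u}\|\le\e_j^2$ for all $S\ge S_j^0$. Then choose $T_j\ge j$ such that $\|\Phi^s_{T_j}\|\le\e_j^2$ and $\rho(T_j,S_j^0)>\e_j$. Finally choose $S_j>S^0_j$ with $\rho(T_j,S_j)=\e_j$. After passing to a subsequence,
$$\widehat U_j:=\Theta_{T_j}U_{T_j}\to U,\qquad \widehat V_j:=\e_j^{-1}\Theta_{T_j}V_{S_j}\to V .$$
The limit $U\colon E^u_1\to N$ is onto, since its rows are orthonormal, and $\|V\|=1$. These limits depend only on the linear parts and on $G$. They do not depend on the connection $\Gamma$.

\medskip\noindent
{\bf Step 3: putting $\Gamma$ in general position.} Let $L\subset E_1^u$ be the tangent space at $q_1$ of the set of points of $E_1^u$ that follow $\Gamma$ into $W^s(\sigma)$. By transversality, $\dim L=k$. If $\alpha$ is a singularity, $L$ contains the flow direction $A_1q_1$. We claim that after an arbitrarily small perturbation,
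\begin{equation}\label{general}
N=U(L)\oplus\RR\,VA^sp .
\end{equation}

Take a basis $w_1,\dots,w_k$ of $L$, with $w_1=A_1q_1$ if $\alpha$ is a singularity, and put $w=A^sp$. Consider
$$\det(Uw_1,\dots,Uw_k,Vw)$$
as a polynomial on $(E_1^u)^k\times E^s$. It is not identically zero, because $U$ is onto and $V\ne0$. So it is non-zero at some $(w_1',\dots,w_k',w')$ arbitrarily close to $(w_1,\dots,w_k,w)$. Put $p'=(A^s)^{-1}w'$, and let $L'$ be the span of the $w_i'$. Put $q_1'=A_1^{-1}w_1'$ if $\alpha$ is a singularity, and $q_1'=q_1$ otherwise.

Fix a section through a point of $\Gamma$, outside the linear neighborhoods and away from $\overline{\Gamma'}$ and from the flow box of Step 1. The forward orbit of $q_1'$ and the backward orbit of $p'$ meet it at two nearby points $z'$ and $z''$. The flow carries $L'$, modulo the flow direction, to a subspace at $z'$ which is almost tangent to $W^s(\sigma)$. Hence some diffeomorphism $h$ of the section, $C^1$ close to the identity, sends $z'$ to $z''$ and this subspace into $T_{z''}W^s(\sigma)$.

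Realize $h$ by Lemma~\ref{realize}. The new field has a transverse connection through $q_1'$ and $p'$. The associated space contains $L'$ and has dimension $k$, so it equals $L'$. Neither $G$ nor the linear parts have changed. This proves the claim, and we drop the primes.

\medskip\noindent
{\bf Step 4: solving the equations.} Choose a small disc $\iota\colon\Delta\to E^s$ through $p$, and let $\Sigma^{in}$ be the associated section. Following the flow along $\Gamma$ defines a smooth map
$$F=(F^c,F^u)$$
from a neighborhood of $(0,q_1)$ in $E_1^s\times E_1^u$ to $\Sigma^{in}$, with $F(0,q_1)=(0,0)$. The derivative $J\colon E_1^u\to E^u$ of $F^u(0,\cdot)$ at $q_1$ is onto, and its kernel is $L$.

Let $Y_j$ be given by \eqref{shift} with
$$y^*=e^{S_jA^s}p,\qquad x^*=(\Phi^u_{T_j})^{-1}q_1 .$$
Then $Y_j\to Y$, and $F$ is the same for all these fields. Given $(c,\zeta)$, we look for a $Y_j$-orbit that passes successively through the points
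\begin{align*}
&\big(e^{(S_j+t)A^s}\iota(c),\ q+b\big)&&\text{in }\Sigma^{out},\\
&\big(p_1+a,\ (\Phi^u_{T_j})^{-1}(q_1+\e_j\eta)\big)&&\text{on entering the chart of }\alpha,\\
&\big(\Phi^s_{T_j}(p_1+a),\ q_1+\e_j\eta\big)&&\text{on leaving that chart},\\
&(\iota(c'),\ \e_j\zeta)&&\text{in }\Sigma^{in},
\end{align*}
with $t\in\RR$ and $\eta\in E_1^u$ bounded. The second and third points always lie on one orbit. By \eqref{split} and \eqref{shift}, the first goes to the second exactly when
\begin{align}
(a,b)&=\Lambda\big(\e_j(\Phi^u_{T_j})^{-1}\eta,\ e^{S_jA^s}v(c,t)\big),\label{e1}\\
\widehat U_j\eta&=\widehat V_j\,v(c,t).\label{e2}
\end{align}
Here \eqref{e2} is the equation $\e_jU_{T_j}\eta=V_{S_j}v$ multiplied by $\e_j^{-1}\Theta_{T_j}$. The third point goes to the fourth exactly when
\begin{align}
\zeta&=\e_j^{-1}F^u\big(\Phi^s_{T_j}(p_1+a),\,q_1+\e_j\eta\big),\label{e3}\\
c'&=F^c\big(\Phi^s_{T_j}(p_1+a),\,q_1+\e_j\eta\big).\label{e4}
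\end{align}

Equations \eqref{e1} and \eqref{e4} define $a,b,c'$ as functions of $(c,t,\eta)$, and these tend to $0$ in the $C^1$ topology on bounded sets. Since $\e_j^{-1}\|\Phi^s_{T_j}\|\to0$, the right-hand side of \eqref{e3} tends to $J\eta$ in the same sense. So the system \eqref{e2}--\eqref{e3} for $(\eta,t)$ converges in the $C^1$ topology to
$$U\eta=V\,v(c,t),\qquad J\eta=\zeta .$$
This system has $u+k+1$ equations and as many unknowns, and $(\eta,t)=(0,0)$ solves it for $(c,\zeta)=(0,0)$. Its derivative there with respect to the unknowns is
$$(\dot\eta,\dot t)\mapsto(U\dot\eta-\dot t\,VA^sp,\ J\dot\eta).$$
This is injective by \eqref{general}, because $\ker J=L$.

Shrink $\Delta$ and choose a small ball $\Omega$. By the implicit function theorem, for large $j$ the system \eqref{e2}--\eqref{e3} has a solution $(\eta_j,t_j)$ on $\Delta\times\Omega$, and these solutions converge in the $C^1$ topology. Condition \eqref{small} holds by the choice of $S_j$.

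Lemma~\ref{criterion} now gives a periodic orbit $R_j$ of index $s-1$ with a transverse connection to $\sigma$. The set $F(0,\cdot)$ is a piece of $W^u(\alpha)\cap\Sigma^{in}$ that does not depend on $j$, and it is transverse to $\{x=0\}$ at the origin. For large $j$ it therefore meets the stable graph of $R_j$ transversely.
\end{proof}

\subsection{Homoclinic loops}

For a loop we need a positive saddle value. It matters in Section~\ref{direct} that the disc $D$ below can be fixed before the loop is chosen.

\begin{Proposition}\label{loop}
Let $\sigma$ be a simple singularity of $Y$ of index $s$, with $I(\sigma)>0$, and fix a box $B$ for it. Let $D\subset\SS^s_Y\setminus\SS^{ss}_Y$ be an embedded closed disc of dimension $s-1$ whose interior meets $W^u(\sigma)$.

Then there are fields converging to $Y$, with hyperbolic periodic orbits $R$ of index $s-1$, such that:
\begin{itemize}
\item there is a transverse connection from $R$ to $\sigma$;
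\item $W^s(R)\cap\Sigma$ contains discs that converge to $D$ in the $C^1$ topology.
\end{itemize}
\end{Proposition}

\begin{proof}
By Lemma~\ref{normal}, and after replacing $D$ by a nearby smooth disc, we may assume that $Y$ is smooth and linear near $\sigma$. Push $D$ forward by the flow into the linear neighborhood. This gives an embedding $\iota\colon\Delta\to E^s\setminus E^{ss}$, which we parametrize so that $p=\iota(0)$ lies on the loop. Choose $q\in E^u$ on the loop.

Apply Section~\ref{transition} to the transition from $\Sigma^{out}$ to $\Sigma^{in}$, using a flow box outside $B$. Here $H_1=\RR^{s-1}$, $E_1=E^u$ and $k=0$, so we identify $N$ with $\RR$. By changing $G$ slightly on $E^s\times0$, we also arrange that $\pi$ does not vanish identically on the leading space.

Let $-\nu+i\omega$ be the leading stable eigenvalue. Let $\ell$ be the linear function on $E^s$, real if $\omega=0$ and complex otherwise, such that
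$$\ker\ell=E^{ss},\qquad \ell(e^{tA^s}y)=e^{(-\nu+i\omega)t}\ell(y),\qquad\ell(p)=1 .$$
Then, for some constant $\kappa\ne0$,
$$e^{\nu S}\pi e^{SA^s}={\rm Re}(\kappa e^{i\omega S}\ell)+o(1)\qquad(S\to\infty).$$
Take $S_j\to\infty$, chosen so that $\kappa e^{i\omega S_j}=-i|\kappa|$ if $\omega\ne0$, and put $\e_j=e^{-\nu S_j}$. Condition \eqref{small} holds because $I(\sigma)>0$. The functions $\widehat V_j=\e_j^{-1}\pi e^{S_jA^s}$ converge to $V=\kappa\ell$ if $\omega=0$, and to $V=|\kappa|\,{\rm Im}\,\ell$ if $\omega\neq0$.

Let $Y_j$ be given by \eqref{shift} with $y^*=e^{S_jA^s}p$ and $x^*=0$. By \eqref{split}, the point $(e^{(S_j+t)A^s}\iota(c),q+b)$ goes to $(\iota(c'),\e_j\zeta)$ exactly when
$$\widehat V_j\,v(c,t)=\pi_1\zeta,\qquad (c',b)=\Lambda\big(\e_j\zeta,\ e^{S_jA^s}v(c,t)\big).$$
For $\zeta=0$, the limit equation $Vv(c,t)=0$ has a solution on the whole of $\Delta$:
$$t=\nu^{-1}\log\ell(\iota(c))\quad\text{if }\omega=0,\qquad t=-\omega^{-1}\arg\ell(\iota(c))\quad\text{if }\omega\ne0 .$$
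These expressions are well defined because $\ell\circ\iota$ does not vanish on the ball $\Delta$ and equals $1$ at its center. Along this solution, the derivative of $Vv$ with respect to $t$ is $-\nu\kappa$ in the first case. In the second it is $|\kappa|\,\omega\,|\ell(e^{tA^s}\iota(c))|$. It never vanishes.

By the implicit function theorem and compactness, there is a ball $\Omega$ such that, for large $j$, the first equation has a solution $t_j$ on $\Delta\times\Omega$, and $t_j$ converges in the $C^1$ topology. The second equation then defines $c_j,b_j\to0$. Lemma~\ref{criterion} gives the periodic orbits. The flow in $B$ does not depend on $j$, so their stable graphs, flowed back to $\Sigma$, converge to $D$.
\end{proof}

\section{Different indices: Proof of Theorems~\ref{A} and~\ref{C}}

Let $\alpha$ and $\sigma$ be hyperbolic critical elements whose continuations are defined on an open set ${\cal U}\subset\cX$. Assume that $\sigma$ is a singularity of index $s$ and that $\alpha$ has index less than $s$. Define two subsets of $\cal U$:
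\begin{itemize}
\item $\cal F$ is the set of $Y$ for which $\alpha_Y$ and $\sigma_Y$ lie in the same class. It is closed in $\cal U$.
\item $\cal T$ is the set of $Y$ that have a hyperbolic periodic orbit $R$ of index $s-1$, with transverse connections from $\alpha_Y$ to $R$ and from $R$ to $\sigma_Y$. It is open.
\end{itemize}

\begin{Lemma}\label{dense}
The set ${\cal T}\cup({\cal U}\setminus{\cal F})$ is open and dense in $\cal U$. For $Y\in{\cal T}\cap{\cal F}$, the orbit $R$ lies in $C(\sigma_Y)$.
\end{Lemma}

\begin{proof}
The second statement follows from $\sigma\dashv\alpha\dashv R\dashv\sigma$. For the first, the boundary of $\cal F$ is nowhere dense, so it suffices to show that $\cal T$ meets every non-empty open set ${\cal V}\subset\cal F$.

Apply Lemma~\ref{generic}(4) to a field in ${\cal V}\cap\cal G$. We get a field in $\cal V$ with a connection from $\alpha$ to $\sigma$. Since $\dim W^u(\alpha)+\dim W^s(\sigma)\ge d+1$, Lemmas~\ref{normal} and~\ref{realize} allow us to make this connection transverse. It then persists on a non-empty open set ${\cal V}'\subset\cal V$.

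Now apply Lemma~\ref{generic}(4) to a field in ${\cal V}'\cap\cal G$. We get a field in ${\cal V}'$ that also has a connection from $\sigma$ to $\alpha$. By Proposition~\ref{hetero}, it is a limit of fields in $\cal T$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{A}]
The fields whose singularities are all hyperbolic form an open and dense set. Each of them has a neighborhood $\cal U$ in which the singularities are exactly the continuations of finitely many points. Apply Lemma~\ref{dense} to every pair of these points with indices $s_1<s_2$. On an open and dense subset of $\cal U$, a class containing such a pair contains a periodic orbit of index $s_2-1$.

For $-X$, the same pair has indices $d-s_2<d-s_1$. So on another open and dense subset, the class contains a periodic orbit of index $d-s_1-1$ for $-X$, that is, of index $s_1$ for $X$. Intersect these two subsets and take the union over all $\cal U$.
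\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{C}]
Since $\cX$ is second countable, countably many triples $({\cal U},\alpha,\sigma)$ cover all the pairs formed by a hyperbolic periodic orbit and a hyperbolic singularity of larger index. Remove from $\cal G$ the nowhere dense sets left over by Lemma~\ref{dense}. This gives the first item. The second item is the first one for $-X$.
\end{proof}

\section{Direct returns: Proof of Theorem~\ref{B}}\label{direct}

Reversing time preserves direct returns and changes the sign of the saddle value. It is therefore enough to treat simple singularities with $I(\sigma)>0$ and to find a periodic orbit of index $s-1$.

We first localize the return. A \emph{frame} consists of:
\begin{itemize}
\item a box $B$ with its neighborhood $\cal U$, as in Section~\ref{boxes};
\item an open set $W\subset B$ containing $\sigma_Y$ for all $Y\in\cal U$;
\item a compact set $K\subset\Sigma$ and a symbol $*\in\{s,ss\}$.
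\end{itemize}
We require that, for every $Y\in\cal U$, the set $\SS^*_Y\cap K$ lie in the interior of a closed disc of full dimension in $\SS^*_Y$. If $*=s$, we also require this disc to be disjoint from $\SS^{ss}_Y$. To a frame we associate the set
$${\cal F}=\big\{Y\in{\cal U}:\ q\dashv_{M\setminus W}p\ \text{ for some }q\in\SS^u_Y\text{ and }p\in\SS^*_Y\cap K\big\},$$
which is closed in $\cal U$.

\begin{Lemma}\label{frames}
There is a countable family of frames with the following property. Whenever a simple singularity $\sigma$ of $X$ with $I(\sigma)>0$ has a direct return, some frame of the family at $\sigma$ satisfies $X\in\cal F$.
\end{Lemma}

\begin{proof}
By second countability, there is a countable family of boxes that contains arbitrarily small boxes for every simple singularity of every field.

Let $q\dashv_Qp$ be a direct return. Take a box $B$ from the family, disjoint from $Q$ and so small that the orbit arcs from $\SS^u_X$ to $q$ and from $p$ to $\SS^s_X$ take time at least $1$. Add these two arcs to $Q$. We get a compact set $Q'$, not containing $\sigma$, and points $q_0\in\SS^u_X$, $p_0\in\SS^s_X$ with $q_0\dashv_{Q'}p_0$.

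Choose a neighborhood $W\subset B\setminus Q'$ of $\sigma$. Put $*=ss$ if $p_0\in\SS^{ss}_X$, and $*=s$ otherwise. Let $K$ be a small compact neighborhood of $p_0$ in $\Sigma$. Then the requirements on a frame hold on a small neighborhood $\cal U$ of $X$. The sets $W$, $K$ and $\cal U$ can all be taken from countable bases.
\end{proof}

The next lemma is the main step. It shows that a persistent direct return reaches not only the stable manifold, but every nearby disc.

\begin{Lemma}\label{swap}
Fix a frame, and let $X_0\in\inte\cal F$ be smooth. Let $D_0\subset\SS^*_{X_0}$ be a smooth closed disc of full dimension whose interior contains $\SS^*_{X_0}\cap K$. If $Y$ is close enough to $X_0$, and the embedded disc $D\subset\Sigma$ is $C^1$ close enough to $D_0$, then $\sigma_Y\dashv p$ holds for $Y$ and some $p\in D$.
\end{Lemma}

\begin{proof}
The conclusion is a closed condition on $(Y,D)$, so we may assume that $Y$ and $D$ are smooth. In this proof $\phi_t$ is the flow of $X_0$.

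Choose $\tau>1$ with $\phi_{[\tau-1,\tau+2]}(D_0)\subset W$. Choose a disc $\Sigma_0\subset\Sigma$, which is a thin neighborhood of $D_0$, such that $\Pi=\phi_{[\tau,\tau+1]}(\Sigma_0)$ is a flow box. We take it so thin that $\Pi$ has a compact neighborhood $\Pi'\subset W$ disjoint from the local unstable manifold of $\sigma$. Let $\chi$ be a smooth function supported in $\Pi'$ and equal to $1$ on $\Pi$. All these choices are independent of $Y$ and $D$.

Put $Y'=Y+\chi\,(X_0-Y)$. This field is smooth, equals $X_0$ on $\Pi$, and tends to $X_0$ with $Y$. Choose a smooth disc $D'\subset\SS^*_{Y'}$ that tends to $D_0$ as $Y\to X_0$. The $Y'$-orbits of $D$ and $D'$ enter $\Pi$ along two smooth discs $\widehat D,\widehat D'\subset\phi_\tau(\Sigma_0)$, both $C^1$ close to $\phi_\tau(D_0)$.

In a fixed tubular neighborhood of $\phi_\tau(D_0)$, extend the difference of the two embeddings by a cutoff. This gives a smooth diffeomorphism $h$ of $\phi_\tau(\Sigma_0)$, supported in a fixed compact subset of the interior, such that $h(\widehat D)=\widehat D'$. It tends to the identity in the $C^1$ topology as $(Y,D)\to(X_0,D_0)$. Realize $h$ in $\Pi$ by Lemma~\ref{realize}, applied to the fixed field $X_0$, and keep $Y'$ outside $\Pi$. The resulting field $Z$ has the following properties.
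\begin{itemize}
\item $Z\to X_0$ as $(Y,D)\to(X_0,D_0)$. Hence $Z\in\cal F$.
\item $Z=Y$ outside $\Pi'$. Hence $\sigma_Z=\sigma_Y$ and $\SS^u_Z=\SS^u_Y$, and the relation $\dashv_{M\setminus W}$ is the same for $Z$ and $Y$.
\item The $Z$-orbits of $D$ leave $\Pi$ along the $Y'$-orbits of $D'$, which do not come back to $\Pi$. Hence $D\subset\SS^*_Z$.
\end{itemize}

The sphere $\SS^*_Z$ is $C^1$ close to $\SS^*_{X_0}$, and $D$ is a disc of full dimension in it that is close to $D_0$. Since $\SS^*_{X_0}\cap K\subset\inte D_0$, it follows that $\SS^*_Z\cap K\subset D$. As $Z\in\cal F$, there are $q\in\SS^u_Y$ and $p\in D$ with $q\dashv_{M\setminus W}p$ for $Z$, and therefore for $Y$. So $\sigma_Y\dashv p$ for $Y$.
\end{proof}

\begin{Lemma}\label{denseB}
For every frame, there is an open and dense subset of $\inte\cal F$ on which $C(\sigma_Y)$ contains a hyperbolic periodic orbit of index $s-1$.
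\end{Lemma}

\begin{proof}
Let $X_0\in\inte\cal F$ be smooth, and let $D_0$ be as in Lemma~\ref{swap}, disjoint from $\SS^{ss}_{X_0}$ if $*=s$. We construct a closed disc $D_1\subset\SS^s_{X_0}\setminus\SS^{ss}_{X_0}$ of dimension $s-1$ as follows. If $*=s$, we enlarge $D_0$ slightly. If $*=ss$, we push $D_0$ slightly off $\SS^{ss}_{X_0}$ along a normal vector field in $\SS^s_{X_0}$, and then thicken it.

In both cases the interior of $D_1$ contains a disc as close to $D_0$ as we wish. By Lemma~\ref{swap}, there are then an open neighborhood ${\cal V}\subset\cal F$ of $X_0$, which can be taken arbitrarily small, and an open $C^1$ neighborhood $\cal D$ of the disc $D_1$ in $\Sigma$, such that
\begin{equation}\label{hit}
\text{for all }Y\in{\cal V}\text{ and }D\in{\cal D},\quad \sigma_Y\dashv p\ \text{ for some }p\in\inte D .
\end{equation}

Take $Y\in{\cal V}\cap\cal G$ so close to $X_0$ that $\SS^s_Y\setminus\SS^{ss}_Y$ contains a disc $D\in\cal D$. By \eqref{hit}, some point $p\in\inte D$ belongs to $C(\sigma_Y)$. By Lemma~\ref{generic}(4), an arbitrarily small perturbation puts $p$ in $W^u(\sigma)$ without changing its forward orbit. The new stable sphere contains a disc of $\cal D$ that avoids the new strong stable sphere and has $p$ in its interior.

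Proposition~\ref{loop} now gives $Z\in\cal V$ with a hyperbolic periodic orbit $R$ of index $s-1$, such that there is a transverse connection from $R$ to $\sigma$ and $W^s(R)$ contains a disc of $\cal D$. Both properties persist on a neighborhood of $Z$ in $\cal V$. For every field in this neighborhood, the first gives $R\dashv\sigma$, and the second gives $\sigma\dashv R$ by \eqref{hit}. Thus $R\subset C(\sigma)$ on an open set that is arbitrarily close to $X_0$. Smooth fields are dense in $\inte\cal F$, so the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{B}]
For each frame of Lemma~\ref{frames}, consider the part of $\cal F$ not covered by Lemma~\ref{denseB}. It is the union of the boundary of $\cal F$ in $\cal U$ and a nowhere dense subset of $\inte\cal F$, so it is nowhere dense.

Start from the open and dense set of fields whose singularities are hyperbolic and whose saddles are simple. Remove the closures of these countably many nowhere dense sets, and also their images under $X\mapsto-X$. A dense $G_\delta$ set remains.

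Let $X$ belong to it, and let $\sigma$ have a direct return. If $I(\sigma)>0$, Lemmas~\ref{frames} and~\ref{denseB} give a periodic orbit of index $s-1$ in $C(\sigma)$. If $I(\sigma)<0$, they give one of index $d-s-1$ for $-X$, that is, of index $s$ for $X$.
\end{proof}

\begin{proof}[\bf Proof of the Corollary]
Item 1 follows from Theorems~\ref{A} and~\ref{B} and Lemma~\ref{generic}(2).

For item 2, Theorem~\ref{A} gives periodic orbits $\gamma_1,\gamma_2\subset C$ of indices $s_1<s_2-1$. The fields for which their continuations lie in the same class form a closed set. There are only countably many such sets to consider, so a generic $X$ lies in the interior of this one. As in the proof of Lemma~\ref{dense}, a first perturbation creates a transverse connection from $\gamma_1$ to $\gamma_2$. A second one keeps it and creates a connection from $\gamma_2$ to $\gamma_1$.
\end{proof}

\end{document}
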